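\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{dfn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}

\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\title{Independent Sets in Few Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mustazee Rahman and B\'alint Vir\'ag, sharpening a theorem of David Gamarnik and Madhu Sudan, showed that a local algorithm on the $d$-regular tree cannot produce an independent set of density above $(1+o(1))\frac{\log d}{d}$. This density is attained, and the semi-random method gets within a constant factor of it in $O(\log d)$ rounds. We determine how many rounds are really needed. Our main result is that the best density after $r$ rounds is
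\[
(1+o(1))\,\frac{\min\{r\log\log d,\ \log d\}}{d}
\]
whenever $r/\log\log d\to\infty$. Thus a fraction $\beta<1$ of the Rahman--Vir\'ag density takes $(\beta+o(1))\log d/\log\log d$ rounds. For every fixed $r\ge1$ we show that the best density has order $(\log^*d)^{r-1}/d$. The algorithms overlap the phases of a greedy procedure. The impossibility results hold for all randomized local algorithms. They use the entropy of a vertex's decision, corrected by a term that measures its conflict with a neighbor.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Local algorithms on the regular tree}

Let $T_d$ be the infinite $d$-regular tree, $d\ge3$. Every vertex receives an independent label, uniform in $[0,1]$. The vertices exchange messages with their neighbors for $r$ rounds, and then each vertex decides whether to join a set. Neither the messages nor the computations are restricted, so a decision may be any function of the labels within distance $r$.

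\begin{dfn}[$r$-factor]
An \emph{$r$-factor} is a process $x=(x_v)_{v\in T_d}$ with values in $\{0,1\}$, obtained by applying one measurable function to the labelled ball of radius $r$ around each vertex. The function must be invariant under the automorphisms of the ball. The \emph{density} of $x$ is $\alpha_x=\bP(x_v=1)$. We call $x$ \emph{independent} if $x_ux_v=0$ almost surely for adjacent $u,v$.
\end{dfn}

On any $d$-regular graph with $n$ vertices and girth greater than $2r+2$, the same rule gives an independent set of expected size $\alpha_xn$. Our subject is the following quantity.

\begin{dfn}[Optimal density]
$\alpha_r(d)=\sup\{\alpha_x : x \text{ is an independent $r$-factor on } T_d\}$.
\end{dfn}

It is known that $\sup_r\alpha_r(d)=(1+o(1))\log d/d$ \cite{LW,RV}. We ask how $\alpha_r(d)$ gets there as $r$ grows.

\subsection{Main results}

Logarithms are natural, and $\log^*d$ is the number of times $\log$ must be applied to $d$ to reach a value at most $1$. All asymptotic notation refers to $d\to\infty$.

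\begin{thm}\label{thm:main}
Uniformly in $r\ge0$,
\begin{equation}\label{eq:mainupper}
\alpha_r(d)\le(1+o(1))\,\frac{\min\{(r+1)\log\log d,\ \log d\}}{d}.
\end{equation}
If $r=r(d)$ satisfies $r/\log\log d\to\infty$, then
\begin{equation}\label{eq:mainsharp}
\alpha_r(d)=(1+o(1))\,\frac{\min\{r\log\log d,\ \log d\}}{d}.
\end{equation}
\end{thm}

The next statement is an immediate consequence.

\begin{cor}[Round complexity]\label{cor:rounds}
Fix $0<\beta<1$. The least $r$ with $\alpha_r(d)\ge\beta\log d/d$ is
\[
(\beta+o(1))\,\frac{\log d}{\log\log d}.
\]
\end{cor}

As far as we know, no lower bound growing with $d$ was available for this problem. The upper bound improves the $O(\log d)$ rounds of the semi-random method by a factor of order $\log\log d$. When the number of rounds is constant the answer has a different form.

\begin{thm}[Constantly many rounds]\label{thm:const}
For every fixed $r\ge1$,
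\[
\alpha_r(d)=\Theta_r\!\left(\frac{(\log^*d)^{r-1}}{d}\right).
\]
\end{thm}

Table~\ref{tab:main} collects the regimes.

\begin{table}[htbp]
\centering
\begin{tabular}{c|c|c|c}
\toprule
{\bf Rounds} & $r$ fixed & $\log\log d\ll r\le\frac{\log d}{\log\log d}$ & $r\ge\frac{\log d}{\log\log d}$\\[3pt]
\midrule
$d\,\alpha_r(d)$ & $\Theta_r((\log^*d)^{r-1})$ & $(1+o(1))\,r\log\log d$ & $(1+o(1))\log d$\\
\bottomrule
\end{tabular}
\caption{The largest density of an independent set after $r$ rounds.}
\label{tab:main}
\end{table}

The results carry over to coloring. Let $q_r(d)$ be the least number of colors with which some $r$-round rule properly colors a part of $T_d$, each vertex being colored with probability at least $1/2$.

\begin{cor}[Coloring]\label{cor:color}
For $r\ge1$ we have $\frac1{2\alpha_r(d)}\le q_r(d)\le\big\lceil\frac1{\alpha_r(d)}\big\rceil$. In particular, coloring half of the vertices with $O(d/\log d)$ colors needs $\Omega(\log d/\log\log d)$ rounds, and $O(\log d/\log\log d)$ rounds suffice.
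\end{cor}

\subsection{Open problems}

We do not determine the order of $\alpha_r(d)$ when $r\to\infty$ and $r=O(\log\log d)$. The bound \eqref{eq:mainupper} holds in that range, but Theorem~\ref{thm:const} shows that it is not sharp for very small $r$. For fixed $r$ we expect a leading constant to exist.

\begin{conj}
For every fixed $r\ge2$, the ratio $d\,\alpha_r(d)/(\log^*d)^{r-1}$ converges as $d\to\infty$.
\end{conj}

Our analysis of the algorithms assumes that balls of radius $r$ are trees. Does the density in \eqref{eq:mainsharp} remain achievable on regular graphs of some constant girth?

\subsection{Organization}

Section~\ref{sec:previous} discusses earlier work. We prove \eqref{eq:mainupper} in Section~\ref{sec:entropy}, give the matching algorithm in Section~\ref{sec:algorithm}, and treat fixed $r$ in Section~\ref{sec:const}. The supporting lemmas are proved in Section~\ref{sec:proofs}.

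\section{Motivation and previous work}\label{sec:previous}

Independent sets are a standard test of what local computation can do on sparse graphs. A random $d$-regular graph has independence ratio $(2+o(1))\log d/d$ \cite{Bol,FL}. Hatami, Lov\'asz and Szegedy \cite{HLS} conjectured that local algorithms reach the optimum. Gamarnik and Sudan \cite{GS} disproved this, and Rahman and Vir\'ag \cite{RV} showed that local algorithms reach asymptotically half of it. The matching density $(1+o(1))\log d/d$ is the one in Shearer's theorem on triangle-free graphs \cite{She}, and Lauer and Wormald \cite{LW} obtained it by a local algorithm. The upper bounds in \cite{GS,RV} do not distinguish between radii.

In distributed computing the radius is the running time \cite{Lin}. Grable and Panconesi \cite{GP} and Pettie and Su \cite{PS} gave semi-random algorithms for coloring graphs without short cycles. For large $d$, the algorithm of \cite{PS} colors graphs of girth five with $d/k$ colors in $O(k+\log^*n)$ rounds, for $k$ up to $(1-o(1))\log d$. The term $O(k)$ corresponds to gaining density $\Theta(1/d)$ per round.

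The closest algorithmic work is that of Khoury and Schild \cite{KS1}. They find a maximal independent set in graphs of girth at least seven and maximum degree $d$ in $O(\log d/\log(\log^*d)+\mathrm{poly}(\log\log n))$ rounds. The idea that large girth lets one compress a greedy order into fewer rounds, with a gain governed by $\log^*d$, is theirs. Our schedules in Sections~\ref{sec:algorithm} and~\ref{sec:const} are further instances of that idea.

The known degree-dependent lower bounds address other problems. Kuhn, Moscibroda and Wattenhofer \cite{KMW} proved an $\Omega(\log d/\log\log d)$ bound for maximal independent set, using graphs whose degrees vary widely. Khoury and Schild \cite{KS2} proved an $\Omega(\log d)$ bound for maximal matching. A common way to limit a local algorithm is to exhibit a graph of large girth that has no good solution. This cannot give Corollary~\ref{cor:rounds}, because by Shearer's theorem every such graph has an independent set of the required size. Barak and Marwaha \cite{BM} point out a similar obstacle for maximum cut.

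Entropy inequalities are an established tool for factors on trees; see \cite{BS}. Martingales indexed by the radius appear in the maximum cut algorithm of El Alaoui, Montanari and Sellke \cite{AMS}. Adding a correction to an entropy to obtain a progress measure is a technique of Movassagh, Szegedy and Wang \cite{MSW}. Their correction is linear, whereas ours is a product of two convex functions. Our proofs use only standard properties of relative entropy, and do not rely on the results above.

\section{The density after $r$ rounds}

\subsection{A universal bound via the corrected entropy}\label{sec:entropy}

Let $\cF_j(v)$ be the $\sigma$-field of the labels within distance $j$ of $v$. For an $r$-factor $y$ put
\[
p_j^y(v)=\bE[y_v\mid\cF_j(v)],\qquad
h_j(y)=\bE\Big[p_j^y\log\frac1{p_j^y}\Big],\qquad
I_j(y)=\frac{h_j(y)-h_{j+1}(y)}{d}.
\]
We drop the vertex when it plays no role. The \emph{posterior} $p^y_j$ is a martingale in $j$, and equals $y_v$ for $j\ge r$. So the \emph{remaining entropy} $h_j(y)$ is nonincreasing in $j$ and vanishes for $j\ge r$. By Jensen's inequality,
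\begin{equation}\label{eq:support}
h_j(y)\le\alpha_y\log\frac{\bP(p_j^y>0)}{\alpha_y}.
\end{equation}

We first explain why entropy alone is not enough. One would like to show that $h_j$ falls slowly. But suppose a vertex becomes a candidate when the sum of its neighbors' labels, modulo one, is below $1/d$, and joins if no neighbor is a candidate. Then almost all of the entropy disappears in the first round, and the density is only $O(1/d)$.

What is limited is the rate at which entropy can be exchanged for the removal of conflicts. Avoiding a neighbor whose posterior is $\theta$ removes only a $\theta$ fraction of a conflict. A vertex has about $\log d$ units of entropy to spend, so it can do little about neighbors whose posterior is below $1/\log d$. The correction below keeps track of this exchange.

Fix an edge $uv$. Let $\xi_j$ denote the labels at distance $j$ from $u$ and $j+1$ from $v$. Let $\zeta_j$ denote the labels at distance $j$ from $v$ and $j+1$ from $u$. Put $\cE_j=\sigma(\xi_0,\zeta_0,\dots,\xi_j,\zeta_j)$, and let $\cE_{-1}$ be trivial. Then
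\[
\cF_j(u)=\cE_{j-1}\vee\sigma(\xi_j),\qquad \cF_j(v)=\cE_{j-1}\vee\sigma(\zeta_j),\qquad \cE_j\subset\cF_{j+1}(u)\cap\cF_{j+1}(v).
\]
We reveal the labels along the chain
\begin{equation}\label{eq:chain}
\cE_{-1}\subset\cF_0(u)\subset\cE_0\subset\cF_1(u)\subset\cE_1\subset\cdots.
\end{equation}
Given two $r$-factors $y,z$ and a member $\cG$ of the chain, write
\[
P(\cG)=\bE[y_u\mid\cG],\qquad Q(\cG)=\bE[z_v\mid\cG],\qquad P_j=P(\cE_j),\qquad Q_j=Q(\cE_j).
\]
For $0\le s<T$ let $\psi_T(s)=-T\log(1-s/T)$. This function is convex. On $[0,cT]$, where $c<1$, it satisfies
\begin{equation}\label{eq:psi}
1\le\psi_T'(s)\le\frac1{1-c},\qquad s\le\psi_T(s)\le\frac{s}{1-c}.
\end{equation}

\begin{dfn}[Corrected entropy]
The \emph{conflict} at $\cG$, with parameters $S,T$, is
\[
\Gamma_{S,T}(\cG)=\bE\big[\psi_S(P(\cG))\,\psi_T(Q(\cG))\big].
\]
The \emph{corrected entropy} at time $j$, with weights $\lambda,\mu$, is
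\[
\lambda h_j(y)+\mu h_j(z)-d\,\Gamma_{S,T}(\cE_{j-1}).
\]
\end{dfn}

The conflict starts at no less than $\alpha_y\alpha_z$. If $y_uz_v=0$, it ends at zero. The next lemma says that the corrected entropy does not increase when $\lambda=T/(1-a)^2$ and $\mu=S/(1-c)^2$. We state it one step at a time, since we will change $S$ and $T$ along the way.

\begin{lem}\label{lem:half}
Let $0<a,c<1$. Consider one step of the chain \eqref{eq:chain}, at the end of which $P\le aS$ and $Q\le cT$ almost surely.
\begin{enumerate}
\item The step $\cE_{j-1}\subset\cF_j(u)$ lowers $\Gamma_{S,T}$ by at most $S(1-c)^{-2}I_j(z)$.
\item The step $\cF_j(u)\subset\cE_j$ lowers $\Gamma_{S,T}$ by at most $T(1-a)^{-2}I_j(y)$.
\end{enumerate}
\end{lem}

We also need an estimate for a whole round that assumes a bound only on the posteriors at time $j$.

\begin{lem}\label{lem:whole}
Let $j\ge0$ and $0<\epsilon<1/2$, and suppose $p_j^y,p_j^z\le\theta$. Then
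\[
\bE[P_jQ_j]\ \ge\ (1-2\epsilon)\,\bE[P_{j-1}Q_{j-1}]-\frac\theta\epsilon\big(I_j(y)+I_j(z)\big)-\frac1d\sqrt{\bE\big[(p_{j+1}^y)^2\big]\,\bE\big[(p_{j+1}^z)^2\big]}.
\]
\end{lem}

Both lemmas are proved in Section~\ref{sec:proofs}. They give the following theorem, which bounds how many members of an independent set can first become noticeable in the same round.

\begin{thm}\label{thm:key}
For every $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. Let $x$ be an independent $r$-factor on $T_d$ of density $\alpha>0$. Let $0\le k\le r$ and $0<\theta\le1$, and suppose that
\[
p_j^x\le\theta\quad\text{for all }0\le j<k,\qquad\qquad \bP(p_k^x>0)\le e^K\alpha.
\]
Then
\[
d\alpha\le(1+\epsilon)K+C_\epsilon(1+\theta\log d).
\]
\end{thm}

\begin{proof}
It is enough to take $\epsilon<1/10$ and prove the bound with $1+O(\epsilon)$ in place of $1+\epsilon$. Note that $K\ge0$, since $\alpha=\bE p_k^x\le\bP(p_k^x>0)$. We may therefore assume $d\alpha\ge1/\epsilon$. Put $\eta=\epsilon^5$.

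\medskip\noindent\emph{Step 1: late and early members.}
Let $\sigma(v)$ be the first $j\in\{k,\dots,r\}$ with $p_j^x(v)\ge\eta$, and $\infty$ if there is none. If $x_v=1$, then $\sigma(v)\le r$. Let $l$ be the least integer with $\bP(x_v=1,\ \sigma(v)\le l)\ge(1-\epsilon)\alpha$, so that $k\le l\le r$. Define the $r$-factors
\[
y_v=x_v\one\{\sigma(v)\ge l\},\qquad z_v=x_v\one\{\sigma(v)\le l\}.
\]
They may overlap. We have $y_uz_v=0$, $\alpha_y\ge\epsilon\alpha$ and $\alpha_z\ge(1-\epsilon)\alpha$. In particular $\alpha_y,\alpha_z\ge1/d$. If $l>k$, then
\begin{equation}\label{eq:ycap}
p^y_{l-1}\le p^x_{l-1}\one\{\sigma\ge l\}\le\eta.
\end{equation}
The posterior $p_l^z$ vanishes outside $\{\sigma\le l\}$. By Doob's inequality this event has probability at most $\alpha/\eta$. Also $p_k^y,p_k^z\le p_k^x$. Hence \eqref{eq:support} gives
\begin{equation}\label{eq:budgets}
\begin{aligned}
h_0(y),\,h_0(z)&\le\alpha\log d, &\qquad h_k(y)&\le\alpha_y\big(K+\log\tfrac1\epsilon\big),\\
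h_k(z)&\le\alpha(K+1), & h_l(z)&\le\alpha\big(1+\log\tfrac1\eta\big).
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 2: little conflict is removed before round $k$.}
We claim that
\begin{equation}\label{eq:early}
\bE[P_{k-1}Q_{k-1}]\ge(1-4\epsilon)\,\alpha_y\alpha_z-\frac\alpha d\Big(1+\frac{2\theta\log d}{\epsilon}\Big).
\end{equation}
For $k=0$ the left side is $\alpha_y\alpha_z$, so let $k\ge1$. Up to $\cE_{k-2}$, the variables $P$ and $Q$ are conditional expectations of $p^y_{k-1}(u)$ and $p^z_{k-1}(v)$. They are therefore at most $\theta$. Apply Lemma~\ref{lem:half} to these steps with $S=T=\theta/\epsilon$ and $a=c=\epsilon$. Together with \eqref{eq:psi} it gives
\[
\bE[P_{k-2}Q_{k-2}]\ge(1-\epsilon)^2\,\Gamma_{S,T}(\cE_{k-2})\ge(1-\epsilon)^2\alpha_y\alpha_z-\frac\theta\epsilon\sum_{j=0}^{k-2}\big(I_j(y)+I_j(z)\big).
\]
Now apply Lemma~\ref{lem:whole} with $j=k-1$; its last term is at most $\alpha/d$. The terms $I_j(y)+I_j(z)$ sum to at most $(h_0(y)+h_0(z))/d$, so \eqref{eq:budgets} yields \eqref{eq:early}.

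\medskip\noindent\emph{Step 3: afterwards the late members pay for the conflict.}
From $\cE_{k-1}$ onwards take $T=1/(1-\epsilon)$, $c=1-\epsilon$ and $a=\epsilon$. Then $Q\le1=cT$ always holds. We choose $S$ as follows.
\begin{itemize}
\item If $l>k$, take $S=\eta/\epsilon$ from $\cE_{k-1}$ to $\cF_{l-1}(u)$. This is allowed by \eqref{eq:ycap}.
\item On all remaining steps up to $\cE_r$, take $S=1/\epsilon$.
\end{itemize}
At $\cE_{k-1}$ the conflict is at least $\bE[P_{k-1}Q_{k-1}]$. By \eqref{eq:psi}, the change of $S$ leaves at least a fraction $1-\epsilon$ of the conflict. At $\cE_r$ the conflict is zero, because $P_rQ_r=y_uz_v=0$.

By Lemma~\ref{lem:half}, the step $\cF_j(u)\subset\cE_j$ costs at most $(1-\epsilon)^{-3}I_j(y)$. The step $\cE_{j-1}\subset\cF_j(u)$ costs at most $\eta\epsilon^{-3}I_j(z)=\epsilon^2I_j(z)$ for $k\le j<l$, and at most $\epsilon^{-3}I_j(z)$ for $j\ge l$. Summing over the steps,
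\begin{equation}\label{eq:late}
(1-\epsilon)\,\bE[P_{k-1}Q_{k-1}]\le\frac1d\Big((1-\epsilon)^{-3}h_k(y)+\epsilon^2h_k(z)+\epsilon^{-3}h_l(z)\Big).
\end{equation}

\medskip\noindent\emph{Step 4: comparison.}
Combine \eqref{eq:budgets}, \eqref{eq:early} and \eqref{eq:late}. For a constant $C'_\epsilon$,
\[
(1-5\epsilon)\,d\,\alpha_y\alpha_z\le(1-\epsilon)^{-3}\alpha_yK+\epsilon^2\alpha K+C'_\epsilon\,\alpha\,(1+\theta\log d).
\]
Divide by $\alpha_y$, and use $\alpha_y\ge\epsilon\alpha$ and $\alpha_z\ge(1-\epsilon)\alpha$. We obtain
\[
(1-5\epsilon)(1-\epsilon)\,d\alpha\le\big((1-\epsilon)^{-3}+\epsilon\big)K+\epsilon^{-1}C'_\epsilon(1+\theta\log d).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound \eqref{eq:mainupper}]
Let $x$ be an independent $r$-factor of density $\alpha$, and put $\theta=1/\log d$. Let $\tau(v)$ be the first $j$ with $p_j^x(v)\ge\theta$. If $x_v=1$, then $\tau(v)\le r$. Thus $x$ is the sum of the independent $r$-factors
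\[
x^{(k)}_v=x_v\one\{\tau(v)=k\},\qquad 0\le k\le r.
\]
Let $\alpha^{(k)}$ be the density of $x^{(k)}$. For $j<k$ the posterior of $x^{(k)}$ is at most $p^x_j\one\{\tau>j\}\le\theta$. At time $k$ it equals $p_k^x\one\{\tau=k\}$, which is either zero or at least $\theta$. It is therefore positive with probability at most $\alpha^{(k)}/\theta$. Theorem~\ref{thm:key} with $K=\log\log d$ gives
\[
d\alpha^{(k)}\le(1+\epsilon)\log\log d+2C_\epsilon.
\]
Summing over $k$ proves the first bound in the minimum.

For the second we may assume $\alpha\ge1/d$. Apply Theorem~\ref{thm:key} to $x$ itself, with $k=0$ and $K=\log d$. This gives $d\alpha\le(1+\epsilon)\log d+2C_\epsilon$, which recovers the bound of \cite{RV}.
\end{proof}

\subsection{A matching algorithm: overlapping the greedy phases}\label{sec:algorithm}

In a greedy algorithm the vertices are split into ordered classes, and each class waits for the earlier ones to decide. A class can save time by avoiding everyone in an earlier class who \emph{might} still join. It then loses more of its own members, which we compensate for by making it larger.

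\begin{dfn}[Schedule]
An \emph{$r$-round schedule} consists of a finite linearly ordered set $\cC$ of classes and a checking time $t(c',c)\in\{1,\dots,r-1\}$ for each pair $c'<c$.
\end{dfn}

Given a schedule and probabilities $\pi_c$ with $\sum_c\pi_c\le1$, the algorithm runs as follows.

\noindent\rule{\textwidth}{0.6pt}
\begin{enumerate}
\item Each vertex independently picks class $c$ with probability $\pi_c$, and is then \emph{alive}. With the remaining probability it picks no class.
\item In round $t=1,\dots,r-1$, a vertex of class $c$ dies if it has a neighbor of some class $c'<c$ with $t(c',c)=t$ that was alive after round $t-1$.
\item In round $r$, a living vertex joins the set unless it has a living neighbor of the same class.
\end{enumerate}
\noindent\rule{\textwidth}{0.6pt}

\medskip
The output is an independent $r$-factor. Indeed, if two adjacent vertices of classes $c'<c$ were both alive at the end, the first would have killed the second in round $t(c',c)$.

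We choose the probabilities so that every class ends with density about $\delta/d$, where $0<\delta\le1$. For $c$ in increasing order and $0\le t\le r-1$, define
\begin{equation}\label{eq:rec}
\rho_c(t)=\sum_{c'<c:\ t(c',c)>t}w_{c'}\big(t(c',c)-1\big),\qquad
w_c(t)=\delta\Big(1+\frac{\rho_c(t)}{d-\rho_c(0)}\Big)^{d-1}.
\end{equation}
Here $w_c(t)$ represents the mean number of living neighbors of class $c$ after round $t$, and $\rho_c(t)$ is the load that class $c$ has yet to avoid. If class $c$ has no check after round $t$, then $w_c(t)=\delta$. For all large $d$,
\begin{equation}\label{eq:wbound}
\rho_c(0)\le\log d\quad\Longrightarrow\quad w_c(t)\le2\delta e^{\rho_c(t)}\ \text{ for all }t,
\end{equation}
because then $(d-1)\rho_c(t)/(d-\rho_c(0))\le\rho_c(t)+O(\log^2d/d)$.

\begin{lem}\label{lem:schedule}
Suppose $\rho_c(0)\le\log d$ for every $c$, and $\sum_cw_c(0)\le d$. Then the algorithm with $\pi_c=w_c(0)/d$ has density $(1+o(1))\,e^{-\delta}\delta|\cC|/d$, uniformly over schedules.
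\end{lem}

The proof is in Section~\ref{sec:proofs}. To gain $\log\log d$ per round we group the classes into blocks. A block avoids all earlier blocks in a single round. It then settles its own conflicts while the later blocks are already under way.

\begin{proof}[Proof of \eqref{eq:mainsharp}]
Only the lower bound remains. Fix $0<\delta<1$, write $\Lambda=\log\log d$, and set
\[
m=\Big\lfloor\frac{\Lambda-3\log\Lambda}{\delta}\Big\rfloor,\qquad B=m\delta,\qquad R=\min\Big\{r-m,\ \Big\lfloor\frac{(1-\delta)\log d}{B}\Big\rfloor\Big\}.
\]
The classes are the pairs $(i,s)$ with $1\le i\le R$ and $1\le s\le m$, in lexicographic order. We call $i$ the block. For $(i',s')<(i,s)$ put
\[
t\big((i',s'),(i,s)\big)=\begin{cases}i&\text{if }i'<i,\\ i+s'&\text{if }i'=i.\end{cases}
\]
This is an $(R+m)$-round schedule, and $R+m\le r$.

We show by induction on $c$ that $\rho_c(0)\le(1-\delta/2)\log d$. Class $(i,s)$ has no check after round $i+s-1$, so
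\begin{equation}\label{eq:done}
w_{(i,s)}(t)=\delta\qquad\text{for }t\ge i+s-1.
\end{equation}
Every check within a block therefore contributes exactly $\delta$ to the load. It follows that $\rho_{(i,s)}(t)\le B$ for $t\ge i$.

Now consider the load of $c=(i,s)$. It involves the earlier blocks as they stand after round $i-1$. By \eqref{eq:done}, each block $i'\le i-m$ contributes exactly $B$. There are fewer than $m$ other earlier blocks. By the induction hypothesis and \eqref{eq:wbound}, each of them contributes at most $2Be^B$. Block $i$ itself contributes at most $B$. Since $e^B\le\log d/\Lambda^3$, for large $d$ we get
\[
\rho_c(0)\le RB+2mBe^B\le(1-\delta)\log d+\frac{2\log d}{\delta\Lambda}\le\Big(1-\frac\delta2\Big)\log d.
\]
This completes the induction. By \eqref{eq:wbound} we also have $\sum_cw_c(0)\le2RB\,d^{1-\delta/2}\le d$.

Lemma~\ref{lem:schedule} now gives density $(1+o(1))e^{-\delta}RB/d$. We have $B=(1-o(1))\Lambda$, and $m=o(r)$ by the assumption on $r$. Hence
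\[
RB\ge(1-\delta-o(1))\min\{r\Lambda,\ \log d\}.
\]
Letting $\delta\to0$ finishes the proof of Theorem~\ref{thm:main}.
\end{proof}

This algorithm uses short messages. A vertex sends its class in the first round, which takes $O_\delta(\log\log d)$ bits, and one bit in each later round.

\subsection{Constantly many rounds}\label{sec:const}

The proof of Theorem~\ref{thm:const} uses the same tools, with a tower of scales in place of the single threshold $1/\log d$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:const}]
Take $\delta=1$. For $r=1$ a single class suffices. For $r\ge2$ let $m=\lfloor\log^*d/(3r)\rfloor$ and $\cC=\{1,\dots,m\}^{r-1}$, ordered lexicographically, and put $N=|\cC|$. Let $t(c',c)$ be the first coordinate in which $c'$ and $c$ differ.

Define $Y_0=1$ and $Y_{n+1}=2\exp(NY_n)$. The numbers $Z_n=NY_n$ satisfy $Z_{n+1}\le2Z_ne^{Z_n}\le\exp(\exp Z_n)$. Hence, for large $d$,
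\[
\log^*Z_{(r-1)m}\le\log^*N+\tfrac23\log^*d<\log^*d-1.
\]
It follows that $NY_{(r-1)m}\le\log d$.

For $0\le t\le r-2$ put $H(c,t)=(r-2-t)m+c_{t+1}$, an integer between $1$ and $(r-1)m$. We claim that $w_c(t)\le Y_{H(c,t)}$, and argue by induction on $c$. Every term $w_{c'}(t')$ in the sum defining $\rho_c(t)$ has either $t'>t$, or $t'=t$ and $c'_{t+1}<c_{t+1}$. In both cases $H(c',t')<H(c,t)$. Thus
\[
\rho_c(t)\le NY_{H(c,t)-1}\le\log d,
\]
and \eqref{eq:wbound} gives the claim. In particular $\sum_cw_c(0)\le\log d$. By Lemma~\ref{lem:schedule} the density is $(e^{-1}+o(1))\,m^{r-1}/d$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:const}]
Let $x$ be an independent $r$-factor of density $\alpha\ge1/d$. Define $g_1=1$ and $g_{i+1}=e^{g_i}$, and let $L=\log^*d$. Then $g_i\ge2^{i-1}\ge i$ and $g_L\ge\log d$. The \emph{level} $\ell_j(v)$ is the largest $i\le L$ such that
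\[
\max_{j'\le j}p^x_{j'}(v)\le g_i^{-2}.
\]
It is $\cF_j(v)$-measurable and nonincreasing in $j$.

\medskip\noindent\emph{Step 1: choosing a sequence of levels.}
We choose $i_0\ge i_1\ge\dots\ge i_{r-1}$ one at a time. Write
\[
A_j=\{\ell_0=i_0,\dots,\ell_j=i_j\},\qquad \beta_j=\bP(\{x_v=1\}\cap A_j),
\]
and put $i_{-1}=L$ and $\beta_{-1}=\alpha$. For $j\le r-2$ there are at most $i_{j-1}$ possible levels, so we can choose $i_j$ with $\beta_j\ge\beta_{j-1}/i_{j-1}$. Since $\sum_{i\ge1}2^{-i}=1$, we can then choose $i_{r-1}$ with $\beta_{r-1}\ge2^{-i_{r-1}}\beta_{r-2}$.

Let $y$ be the independent $r$-factor $y_v=x_v\one_{A_{r-1}}$. Then $\alpha_y=\beta_{r-1}$, and for $0\le j\le r-1$,
\begin{equation}\label{eq:levels}
\alpha_y\ge\alpha L^{-(r-1)}2^{-i_{r-1}},\qquad \frac{\beta_j}{\alpha_y}\le e^{(r+1)i_j},\qquad p_j^y\le\theta_j:=g_{i_j}^{-2}.
\end{equation}

\medskip\noindent\emph{Step 2: the remaining entropy.}
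We claim that
\begin{equation}\label{eq:levelentropy}
h_j(y)\le(r+3)\,g_{i_j}\alpha_y\qquad(0\le j\le r-1).
\end{equation}
Write $i=i_j$. If $i=L$, then \eqref{eq:support} and \eqref{eq:levels} give $h_j(y)\le\alpha_y(\log d+rL)$, which is enough.

If $i<L$, let $j'\le j$ be the first index with $i_{j'}=i$. On $A_{j'}$ the running maximum of the posterior first exceeds $g_{i+1}^{-2}$ at time $j'$. So $p^x_{j'}>g_{i+1}^{-2}$ on $A_{j'}$, and $\bP(A_{j'})\le g_{i+1}^2\beta_{j'}$. The posterior $p_j^y$ vanishes outside $A_{j'}$. Hence \eqref{eq:support} and \eqref{eq:levels} give $h_j(y)\le\alpha_y(2g_i+(r+1)i)$. This proves \eqref{eq:levelentropy}.

\medskip\noindent\emph{Step 3: the conflict.}
Take $z=y$. Apply Lemma~\ref{lem:whole} for $j=0,\dots,r-2$ with $\epsilon=1/(4r)$, and note that $\bE[(p^y_{j+1})^2]\le\theta_{j+1}\alpha_y$. We get
\[
\bE[P_{r-2}Q_{r-2}]\ge\frac{\alpha_y^2}2-\sum_{j=0}^{r-2}\Big(8r\,\theta_jI_j(y)+\frac{\theta_{j+1}\alpha_y}{d}\Big).
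\]
By Lemma~\ref{lem:last} below, the left side is at most $2\theta_{r-1}I_{r-1}(y)$. Now use $I_j(y)\le h_j(y)/d$, the bound \eqref{eq:levelentropy}, and $i_j\ge i_{r-1}$. For a constant $C_r$ this gives
\[
d\alpha_y\le\frac{C_r}{g_{i_{r-1}}}\le2C_r\,2^{-i_{r-1}}.
\]
Comparing with \eqref{eq:levels}, we conclude that $d\alpha\le2C_rL^{r-1}$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Preparation}

For $s\ge0$ and $t>0$ let
\[
D(s\|t)=s\log\frac st-s+t=\int_t^s\frac{s-w}{w}\,dw,
\]
and let $D(0\|0)=0$. This function is nonnegative and jointly convex, and $D(0\|t)=t$. If $X\ge0$ is bounded and $Y$ is a conditional expectation of $X$, then $\bE D(X\|Y)=\bE[X\log X]-\bE[Y\log Y]$. Among constants $t$, the value $\bE D(X\|t)$ is smallest at $t=\bE X$.

The first lemma says that one branch of the tree carries at most a $1/d$ share of what a vertex learns in a round.

\begin{lem}\label{lem:share}
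For all $r$-factors $y,z$ and all $j\ge0$:
\begin{enumerate}
\item $\bE D\big(P_j\,\|\,p_j^y(u)\big)\le I_j(y)$ and $\bE\big[(P_j-p_j^y(u))^2\big]\le\frac1d\bE\big[(p^y_{j+1})^2\big]$.
\item The same bounds hold for $Q_j$ and $p_j^z(v)$, with $z$ in place of $y$.
\item $\bE D\big(Q(\cF_j(u))\,\|\,Q_{j-1}\big)\le I_j(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Condition on $\cF_j(u)$. The labels at distance $j+1$ from $u$ form $d$ independent groups, one for each branch at $u$. The group in the branch of $v$ is $\zeta_j$, and $P_j$ is the conditional expectation of $p^y_{j+1}(u)$ given this group.

Where $p_j^y(u)>0$, regard $p^y_{j+1}(u)/p^y_j(u)$ as a probability density with respect to the product law of the groups. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. Multiply this inequality by $p_j^y(u)$ and take expectations. The $d$ branches contribute equally by symmetry, so
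\[
d\,\bE D\big(P_j\|p^y_j(u)\big)\le\bE D\big(p^y_{j+1}\|p_j^y\big)=h_j(y)-h_{j+1}(y).
\]
Likewise, the variables $P_j-p^y_j(u)$ for the $d$ branches are projections of $p^y_{j+1}(u)-p^y_j(u)$ onto mutually orthogonal subspaces of $L^2$. Bessel's inequality gives the second bound in part~1. Part~2 follows by exchanging the roles of $u$ and $v$.

For part~3, integrating out $\zeta_j$ turns $Q_j$ into $Q(\cF_j(u))$, and turns $p_j^z(v)$ into $Q_{j-1}$. The claim follows from part~2 and the joint convexity of $D$.
\end{proof}

The second lemma is the reason for the choice of $\psi_T$.

\begin{lem}\label{lem:gibbs}
Let $f$ be convex and continuously differentiable on $[0,s]$, with $f(0)=0$ and $1\le f'\le M$. Let $X\in[0,s]$ and $Y\in[0,t]$ be random variables, where $t<T$. Then
\[
\bE[f(X)\psi_T(Y)]\ge f(\bE X)\,\psi_T(\bE Y)-TM^2\,\bE D(X\|\bE X).
\]
\end{lem}

\begin{proof}
We may assume $\bE X>0$. Put $F=f(X)$ and $G=\psi_T(Y)$. The Gibbs variational inequality, applied to the density $F/\bE F$ and the function $-G/T$, gives
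\[
\bE[FG]\ge-T\,\bE F\,\log\bE e^{-G/T}-T\,\bE D(F\|\bE F).
\]
Since $e^{-G/T}=1-Y/T$, the first term on the right equals $\bE F\cdot\psi_T(\bE Y)$. By convexity $\bE F\ge f(\bE X)$.

For the second term, let $b'\in[0,s]$ and $b\in(0,s]$. A change of variables and the bound $f(w)\ge w$ give
\[
D\big(f(b')\|f(b)\big)=\int_b^{b'}\frac{(f(b')-f(w))\,f'(w)}{f(w)}\,dw\le M^2D(b'\|b).
\]
Therefore $\bE D(F\|\bE F)\le\bE D(F\|f(\bE X))\le M^2\,\bE D(X\|\bE X)$.
\end{proof}

\subsection{Proofs for Section~\ref{sec:entropy}}

\begin{proof}[Proof of Lemma~\ref{lem:half}]
For the step $\cF_j(u)\subset\cE_j$, condition on $\cF_j(u)$. Apply Lemma~\ref{lem:gibbs} with $X=P_j$, $Y=Q_j$, $f=\psi_S$ and $M=1/(1-a)$. After taking expectations, the loss is at most
\[
T(1-a)^{-2}\,\bE D\big(P_j\|p_j^y(u)\big),
\]
and Lemma~\ref{lem:share}(1) applies.

For the step $\cE_{j-1}\subset\cF_j(u)$, condition on $\cE_{j-1}$. Apply Lemma~\ref{lem:gibbs} with $X=Q(\cF_j(u))$, $Y=P(\cF_j(u))$, $f=\psi_T$ and $M=1/(1-c)$, and with $S$ in place of $T$. Then use Lemma~\ref{lem:share}(3).
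\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:whole}]
Write $p=p_j^y(u)$ and $q=p_j^z(v)$. We start from the identity
\begin{equation}\label{eq:bilinear}
P_jQ_j=P_jq+pQ_j-pq+(P_j-p)(Q_j-q).
\end{equation}
Given $\cE_{j-1}$, the variable $p$ depends only on $\xi_j$, and $q$ only on $\zeta_j$. Hence
\begin{equation}\label{eq:pq}
\bE[pq]=\bE[P_{j-1}Q_{j-1}],\qquad \bE[q\mid\cF_j(u)]=Q_{j-1}.
\end{equation}
Let $T=\theta/\epsilon$, so that $q\ge(1-\epsilon)\psi_T(q)$ by \eqref{eq:psi}. Apply Lemma~\ref{lem:gibbs} conditionally on $\cF_j(u)$, with $X=P_j$, $Y=q$ and $f$ the identity. With Lemma~\ref{lem:share}(1) this gives
\[
\bE[P_jq]\ge(1-\epsilon)\,\bE[p\,Q_{j-1}]-T\,I_j(y)=(1-\epsilon)\,\bE[P_{j-1}Q_{j-1}]-T\,I_j(y).
\]
Symmetrically, $\bE[pQ_j]\ge(1-\epsilon)\bE[P_{j-1}Q_{j-1}]-TI_j(z)$. The last term of \eqref{eq:bilinear} is bounded by the Cauchy--Schwarz inequality and the second-moment bounds of Lemma~\ref{lem:share}. Adding the four terms proves the lemma.
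\end{proof}

\subsection{Proof for Section~\ref{sec:algorithm}}

\begin{proof}[Proof of Lemma~\ref{lem:schedule}]
Whether a vertex is alive depends only on paths from it along which the class strictly decreases. Suppose a vertex has class $c$, and one of its neighbors has class at most $c$. Then the status of that neighbor is determined inside its own branch, and different branches are independent.

Consider a branch on its own, that is, a rooted tree in which every vertex has $d-1$ children. We claim that its root has class $c$ and is alive after round $t$ with probability $w_c(t)/d$. Assume this for all classes below $c$. A given child kills a root of class $c$ by round $t$ with probability
\[
\frac1d\sum_{c'<c:\ t(c',c)\le t}w_{c'}\big(t(c',c)-1\big)=\frac{\rho_c(0)-\rho_c(t)}{d},
\]
because the events for different $c'$ are disjoint. The probability in the claim is therefore
\[
\pi_c\Big(1-\frac{\rho_c(0)-\rho_c(t)}{d}\Big)^{d-1}.
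\]
By \eqref{eq:rec} this equals $w_c(t)/d$.

In $T_d$, a vertex of class $c$ joins exactly when none of its $d$ neighbors kills it and none is a living vertex of class $c$ after round $r-1$. For each neighbor these two events are disjoint, with probabilities $\rho_c(0)/d$ and $\delta/d$. So class $c$ contributes
\[
\pi_c\Big(1-\frac{\rho_c(0)+\delta}{d}\Big)^d=\frac\delta d\Big(1-\frac{\rho_c(0)}d\Big)\Big(1-\frac{\delta}{d-\rho_c(0)}\Big)^d=(1+o(1))\frac{\delta e^{-\delta}}{d}
\]
to the density. Summing over $c$ completes the proof.
\end{proof}

\subsection{Remaining proofs}

The last round admits a better estimate than Lemma~\ref{lem:whole}. It was used in Section~\ref{sec:const}.

\begin{lem}\label{lem:last}
Let $r\ge1$, and let $y=z$ be an independent $r$-factor with $p^y_{r-1}\le\theta$. Then
\[
\bE[P_{r-2}Q_{r-2}]\le2\theta I_{r-1}(y).
\]
\end{lem}

\begin{proof}
Given $\cE_{r-1}$, the decision $y_u$ depends only on $\xi_r$, and $y_v$ only on $\zeta_r$. Hence
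\[
P_{r-1}Q_{r-1}=\bE[y_uy_v\mid\cE_{r-1}]=0.
\]
Write $p=p^y_{r-1}(u)$ and $q=p^y_{r-1}(v)$. Since $D(0\|t)=t$,
\[
pq\le\theta\big(p\,\one\{P_{r-1}=0\}+q\,\one\{Q_{r-1}=0\}\big)\le\theta\big(D(P_{r-1}\|p)+D(Q_{r-1}\|q)\big).
\]
Take expectations, and use \eqref{eq:pq} and Lemma~\ref{lem:share}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:color}]
Each color class is an independent $r$-factor, so $q_r(d)\,\alpha_r(d)\ge1/2$.

Conversely, take an independent $r$-factor of density $\alpha\ge0.7\,\alpha_r(d)$. Split each label into $q=\lceil1/\alpha_r(d)\rceil$ independent labels, and run $q$ independent copies of the factor. Color a vertex with the index of the first copy that contains it. This coloring is proper. A vertex stays uncolored with probability $(1-\alpha)^q\le e^{-0.7}<1/2$. The last sentence of the corollary follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
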